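\documentclass[10pt,letterpaper,onecolumn,conference]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noend]{algpseudocode}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\para}[1]{\smallskip\noindent\emph{#1}}
\newcommand{\Oh}{\widehat{O}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\indeg}{\mathrm{indeg}}

\begin{document}
\title{Maximal $k$-Edge- and $k$-Vertex-Connected Subgraphs of Directed Graphs in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The maximal $k$-edge-connected and $k$-vertex-connected subgraphs of a directed graph are the fault-tolerant analogues of its strongly connected components. For a digraph with $n$ vertices and $m$ edges, the best known time bound for computing them is $O(\min\{m^{3/2},n^2\})$ even for $k=2$. It has been asked since 2014 whether linear time is possible. We settle this question up to a subpolynomial factor, for every constant $k$. Our randomized algorithm takes time $k\cdot m^{1+o(1)}$ for edge connectivity and $k^{O(1)}m^{1+o(1)}$ for vertex connectivity.

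Within the same total time the algorithm maintains the subgraphs under edge deletions. In particular, it detects the moment at which a digraph stops being $k$-connected. Almost-linear total time for this task was known only for $k=1$. The main step carries the layer separators used in symbolic end-component decomposition over from breadth-first search levels to the dual potentials of a flow problem.
\end{abstract}

\section{Introduction}
Strongly connected components (SCCs) tell us which parts of a directed network can communicate. They do not tell us which parts can still do so after a few failures. This paper is about the decomposition that answers the second question. We define it, review the known algorithms, and then describe our results.

\para{Maximal $k$-connected subgraphs.}
A digraph is \emph{$k$-edge-connected} if it is strongly connected after the removal of any set of fewer than $k$ edges. It is \emph{$k$-vertex-connected} if it has more than $k$ vertices and is strongly connected after the removal of any set of fewer than $k$ vertices. Given a digraph $G$ with $n$ vertices and $m$ edges, the task is to list the maximal vertex sets that induce such a graph. These sets differ from the $k$-edge-connected \emph{components}, whose connecting paths may leave the component.

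The difficulty is that cuts cascade: removing one small cut creates new ones, possibly for $\Omega(n)$ rounds. The same happens in the maximal end-component (MEC) decomposition of Markov decision processes.

\para{Decremental model.}
A \emph{decremental} algorithm receives edge deletions one at a time and updates its output after each of them. Its cost is the total time, including preprocessing. The static problem is the case without deletions.

\para{Previous results and main open question.}
\begin{itemize}
\item \emph{Static algorithms.} Repeated use of Gabow's cut algorithm~\cite{Gabow} solves the edge version in time $\widetilde O(kmn)$. For $k=2$ and both versions, Henzinger, Krinninger and Loitzenbauer~\cite{HKL} obtained $O(n^2)$, and Chechik et al.~\cite{CHILP17} obtained $O(m^{3/2})$. In the edge version these bounds extend to constant $k$ with an extra logarithmic factor, and Forster et al.~\cite{FNSYY} gave a randomized $\widetilde O(k^{3/2}m^{3/2})$ bound. A \emph{single} directed minimum cut can now be found in almost-linear time~\cite{FLSW}, but this does not handle cascades. For \emph{undirected} graphs and small $k$, the edge version takes almost-linear time~\cite{SY}.
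\item \emph{Dynamic algorithms.} SCCs can be maintained under deletions in near-linear expected time~\cite{BPW} and in almost-linear deterministic time~\cite{BCK24}. For $2$-connectivity the known decremental bound is $O(mn\log n)$~\cite{GHIKP}. Saranurak, Xie and Zhou~\cite{SXZ} recently showed how to test $k$-edge-connectivity of a digraph under \emph{insertions} in total time $O(km\log n)$. They note that no nontrivial dynamic algorithm was previously known for $k\ge3$.
\end{itemize}
Georgiadis, Italiano, Laura and Parotsidis~\cite{GILP} asked whether the maximal $2$-edge- or $2$-vertex-connected subgraphs of a digraph can be found in linear time. To our knowledge, the exponent $3/2$ for sparse digraphs has not been improved for any $k\ge2$ in either version.

\para{Our contributions.}
\begin{enumerate}
\item We compute the maximal $k$-edge-connected subgraphs of a digraph in time $k\cdot m^{1+o(1)}$, and the maximal $k$-vertex-connected subgraphs in time $k^{O(1)}m^{1+o(1)}$.
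\item We maintain both under edge deletions within the same total time (Theorem~\ref{thm:main}).
\end{enumerate}
The algorithm is Monte Carlo. It answers the question of~\cite{GILP} up to the factor $m^{o(1)}$; we do not obtain strictly linear time.

\para{Technical contribution.}
Our starting point is the symbolic MEC algorithm of Chatterjee, Dvo\v{r}\'ak, Henzinger and Svozil~\cite{CDHS}, which controls cascades by a dichotomy. A shallow breadth-first layering is cheap to work with. A deep one contains a thin layer, the separator of Chechik et al.~\cite{CHILP16}, at which the graph is cut. Finished parts are collapsed, and a dominant part is continued in place. We apply this scheme to higher connectivity in three steps.

(1)~We replace breadth-first levels by the dual potentials of a flow problem, which we call heights. A deleted arc loses its capacity gradually. While its head is low, every reduction lowers a potential function. Once its head is high, we cut at a thin layer and collapse the part above it. The thinness of the layer is what lets us charge the collapse to the collapsed part alone. Heights are updated by the cut-toggling method of van den Brand et al.~\cite{BCK24}, who applied it to decremental flows and SCCs. Their data structure is also used in~\cite{LW}, and together with ball growing in~\cite{CLMW}. Turning cut arcs into demands is familiar from expander pruning~\cite{SW}.

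(2)~A binary tree of these structures watches many terminals at once for small cuts of small volume. The tree and the volume penalty come from Quanrud's static \emph{shrink-wrapping}~\cite{Quanrud}. Step~(1) is what makes them work under deletions.

(3)~The terminals are random, and the cuts they find determine the later graphs, so a direct hitting-set argument fails. We arrange the removals in rounds whose outcome is, with high probability, a fixed function of the graph.

\para{Implications.}
A digraph is $k$-connected exactly when its whole vertex set is reported. Hence $k$-edge-connectivity of a digraph can be tested under deletions in total time $k\cdot m^{1+o(1)}$. This is a decremental counterpart of~\cite{SXZ}. For $k$-vertex-connectivity the total time is $k^{O(1)}m^{1+o(1)}$.

\section{Preliminaries}
\para{Conventions.}
Graphs have no loops, and in the vertex version they have no parallel edges. We assume $n,k\le m$. The letter $m$ always refers to the input graph. The notation $\Oh(\cdot)$ hides a factor $m^{o(1)}$, and all capacities, demands and network sizes are at most $m^{O(1)}$. \emph{High probability} means $1-m^{-c}$ for any desired constant $c$. Arithmetic operations have unit cost (see Remark~\ref{rem:round}). For a function $w$ on vertices we write $w(S)=\sum_{v\in S}w(v)$. We put $z^+=\max\{z,0\}$ and $z^-=\max\{-z,0\}$.

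\para{Sides and pieces.}
We treat both versions together and just say \emph{$k$-connected}. Let $S$ be a set of vertices of a digraph $\Gamma$.
\begin{itemize}
\item In the edge version, $\partial^-S$ and $\partial^+S$ are the sets of edges entering and leaving $S$.
\item In the vertex version, they are the sets of in-neighbors and out-neighbors of $S$ outside $S$.
\end{itemize}
A \emph{side} is a nonempty set $S$ together with a sign for which $|\partial S|<k$; we omit the sign from the notation. Its \emph{piece} $\overline S$ is $S$ in the edge version and $S\cup\partial S$ in the vertex version. The side is \emph{proper} if $\overline S\ne V(\Gamma)$. In that case $V(\Gamma)\setminus\overline S$ is a side of the other sign, the \emph{opposite} side. A digraph (with more than $k$ vertices in the vertex version) is $k$-connected iff it has no proper side.

\begin{lemma}\label{lem:split}
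Let $S$ be a side of $\Gamma$ with piece $\overline S$, and let $\Gamma'$ arise from $\Gamma$ by edge deletions. The maximal $k$-connected sets of $\Gamma'$ are those of $\Gamma'[\overline S]$ together with those of $\Gamma'-S$, and no set is of both kinds.
\end{lemma}
\begin{proof}
Let $X$ be $k$-connected in $\Gamma'$. If $X$ met both $S$ and the complement of $\overline S$, then removing $\partial S$ would destroy the strong connectivity of $\Gamma'[X]$. So $X\subseteq\overline S$ or $X\cap S=\emptyset$. Both cannot hold, because $\overline S\setminus S$ is empty in the edge version and has fewer than $k$ vertices in the vertex version. Hence every $k$-connected superset of $X$ is of the same kind as $X$, and maximality is preserved.
\end{proof}

\section{Algorithmic Tools}
We use two known results and one separator lemma. In auxiliary networks we speak of \emph{nodes} and \emph{arcs}.

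\subsection{Flows}
\begin{theorem}[\cite{BCK23,BCK24}]\label{thm:flow}
Consider a directed network of size $\mu$ with integer capacities, a source and a sink. A maximum flow can be computed deterministically in time $\Oh(\mu)$. For a fixed $k$, one can deterministically report after each arc deletion whether a flow of value $k$ still exists, in total time $\Oh(\mu)$.
\end{theorem}

\subsection{Min-Ratio Cuts}
Consider a connected undirected multigraph of size at most $\mu$ with edge weights $\tilde u_a\in[m^{-O(1)},m^{O(1)}]$. Let $\tilde u(X)$ be the weight of the cut $X$. Each node has a potential, initially zero, and a polynomially bounded value $\tilde\gamma(x)$. These values sum to zero.

\begin{theorem}[{\cite[Definition 5.2 and Theorem 5.4]{BCK24}}]\label{thm:ratio}
For some $1\le\alpha\le m^{o(1)}$ and any given $\tau>0$, there is a deterministic data structure that supports edge insertions and deletions, moving an amount between two entries of $\tilde\gamma$, and reading a potential. After each update it returns numbers $\beta\ge0$ and $\omega>0$ that describe an implicit cut $C$ with
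\[
\tilde\gamma(C)=-\beta,\qquad \tilde u(C)\le\omega,\qquad
\frac{\beta}{\omega}\ge\frac{|\tilde\gamma(X)|}{\alpha\,\tilde u(X)}\quad\text{for every cut }X.
\]
For $0<\eta\le1/\omega$, a \emph{toggle} adds $\eta$ to the potentials in $C$ and reports some edges. These include every edge $a$ whose potential difference has changed by at least $\tau/\tilde u_a$ since it was inserted or last reported. Initialization takes time $\Oh(\mu)$, each operation takes amortized time $\Oh(1)$, and $t$ toggles report $\Oh(t/\tau)$ edges in total.\footnote{The bounds in~\cite{BCK24} refer to the size of the graph itself. The form above follows by padding graphs to at least $2^{\sqrt{\log m}}$ edges and rebuilding after linearly many updates.}
\end{theorem}

\subsection{Separators}
The separator in~\cite{CHILP16,CDHS} is a thin layer of a deep breadth-first search. We need it for real-valued levels, where an arc may cross many layers but is then proportionally narrow.

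Consider a network with at most $2^q$ arcs, for an integer $q\ge1$, and without isolated nodes. Each node has a \emph{height} $y_x$, and a root $\rho$ has height $0$. An arc $a=(x,z)$ has \emph{rise} $\Delta_a=y_z-y_x$ and a \emph{width} $u_a>0$ with $u_a|\Delta_a|\le1$. For a node set $S$, let $\deg(S)$ be the number of arcs with an end in $S$. Let $u(S)$ be the total width of the arcs with exactly one end in $S$.

Fix $H>0$ and a node $v$ with $y_v>H$. For $\theta\in[0,H]$, let $S_\theta$ be the connected component of $v$, ignoring directions, among the nodes of height greater than $\theta$.

\begin{lemma}\label{lem:sep}
Some $S=S_\theta$ satisfies $u(S)\le 2q\deg(S)/H$. A procedure \textsc{Separator}$(v)$ finds such a set with $O(\deg(S))$ height queries and heap operations.
\end{lemma}
\begin{proof}
Divide $[0,H]$ into $q$ intervals of equal length. Since $1\le\deg(S_\theta)\le2^q$, one interval $[\theta_1,\theta_2]$ has $\deg(S_{\theta_1})\le2\deg(S_{\theta_2})$. An arc contributes to $u(S_\theta)$ only when $\theta$ lies between the heights of its ends. As $u_a|\Delta_a|\le1$,
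\[
\int_{\theta_1}^{\theta_2}u(S_\theta)\,d\theta\le\deg(S_{\theta_1})\le2\deg(S_{\theta_2}).
\]
So some $\theta$ in this interval has $u(S_\theta)\le2q\deg(S_{\theta_2})/H\le2q\deg(S_\theta)/H$.

The procedure computes $S_H$ by graph search and keeps its boundary arcs in a heap, keyed by the height of the outer end. While the inequality fails, it lowers $\theta$ to just below the largest key and resumes the search. It thus visits the distinct sets $S_\theta$ in increasing order, and it touches only arcs incident to the set it returns.
\end{proof}

\section{Detecting Small Cuts under Deletions}\label{sec:detect}
This section is deterministic. We first maintain a growing set that contains a minimizer of a cut function. We then combine such sets to watch many terminals.

\subsection{Enclosures}
Let $D$ be a network with positive integer capacities $c_a$ and integer node demands $d(x)$ of either sign. Let $c_D^-(X)$ be the capacity of the arcs that currently enter $X$. The function
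\[
g(X)=c_D^-(X)-d(X)
\]
is submodular. There are two operations. \textsc{Delete}$(a)$ removes an arc from $D$. \textsc{Insert}$(v)$ adds a node of $D$ to a set $U$, the \emph{scope}, which is initially empty. We are given a number $\mu$ that bounds $\sum_{x\in U}(1+\indeg(x))$ at all times, where in-degrees refer to the initial network.

An \emph{enclosure} is a set $Z\subseteq U$ that only grows and that satisfies, after every operation,
\begin{equation}\label{eq:encl}
g(X\cap Z)\le g(X)\ \text{ for all }X\subseteq U,\qquad\text{and}\qquad g(Z)\le0 .
\end{equation}

\subsection{Algorithm Description}
Choose an integer $P=m^{O(1)}$ that exceeds $\mu$, the sum $\sum_ac_a+\sum_x|d(x)|$, and a sufficiently large constant. Put
\[
H=P^2,\qquad \varepsilon=1/(24H),\qquad q=\lceil\log_2P\rceil .
\]

\para{The working network.}
The nodes in $A=U\setminus Z$ are \emph{active}. The network $N$ consists of $A$, a root $\rho$, and the following arcs:
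\begin{itemize}
\item every arc of $D$ with head in $A$ and tail outside $Z$, where a tail outside $U$ is replaced by $\rho$;
\item a \emph{return arc} $(x,\rho)$ of capacity $P^4$ for every $x\in A$;
\item during an operation, one \emph{temporary} arc that is not in $D$.
\end{itemize}
Thus $N$ has at most $\mu+1\le2^q$ arcs at any time, and at most $2\mu$ arcs over its lifetime. Each active node has a working demand $b(x)$ and a height $y_x$, and $y_\rho=0$. The \emph{slack} of $X\subseteq A$ is $s(X)=c_N^-(X)-b(X)$. Let $d_Z(x)$ be $d(x)$ plus the capacity of the arcs of $D$ from $x$ to $Z$.

The rise $\Delta_a$ of an arc of $N$ determines its width and its \emph{flow}:
\[
u_a=\frac1{1/c_a+|\Delta_a|},\qquad
\varphi_a=\begin{cases}u_a/2&\text{if }\Delta_a\le0,\\ c_a-u_a/2&\text{if }\Delta_a\ge0.\end{cases}
\]
Both $\varphi_a$ and $c_a-\varphi_a$ are at least $u_a/2$. For $x\in A$ let $\gamma(x)$ be the flow into $x$, minus the flow out of $x$, minus $b(x)$. Put $\gamma(\rho)=-\gamma(A)$. For $X\subseteq A$ we then have
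\begin{equation}\label{eq:slack}
s(X)=\gamma(X)+\sum_{a\text{ enters }X}(c_a-\varphi_a)+\sum_{a\text{ leaves }X}\varphi_a .
\end{equation}
The heights are \emph{centered} if $|\gamma(X)|\le u(X)/4$ for all $X\subseteq A$.

\para{Centering.}
We keep $N$, without directions, in the structure of Theorem~\ref{thm:ratio} with $\tau=1/(32\alpha)$. Heights are its potentials, measured relative to $\rho$.\footnote{We allocate $\mu$ nodes in advance. An unused node has $\tilde\gamma=0$ and hangs from $\rho$ by a dummy edge whose reports are ignored. An offset stored when the node becomes active sets its height to zero.} Each arc stores the width $\tilde u_a$ and the flow $\tilde\varphi_a$ that it had at its last \emph{refresh}, and $\tilde\gamma$ is defined like $\gamma$ from the stored flows. An arc is refreshed, that is, reinserted with current values, whenever it is created, modified or reported.

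The procedure \textsc{Center} toggles by $\eta=\tau/\omega$ and refreshes the reported arcs, for as long as $\beta/\omega>1/(8\alpha)$.

\para{The operations.}
\textsc{Insert}$(v)$ makes $v$ active with $y_v=0$ and $b(v)=d_Z(v)$, and updates $N$ accordingly. It then adds a temporary arc $(\rho,v)$ of capacity $P$ and calls \textsc{Drain} on it (Figure~\ref{fig:drain}). \textsc{Delete}$(a)$ removes $a$ from $D$. If $a$ is in $N$, it stays there as the temporary arc and we call \textsc{Drain}$(a)$.

\begin{figure}[ht]
\begin{algorithmic}[1]
\Procedure{Drain}{$a$}\Comment{$a$ is the temporary arc and $v$ is its head}
\Loop
\State \Call{Center}{}
\If{$y_v>H$}
\State \textsc{Collapse}$(\textsc{Separator}(v))$; \Return
\EndIf
\If{$c_a\le1/H$}
\State remove $a$ from $N$; $b(v)\gets b(v)-c_a$; \Return\label{ln:remove}\Comment{removal}
\EndIf
\State $c_a\gets c_a-(c_a-\varphi_a)/4$\Comment{shrink}
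\EndLoop
\EndProcedure
\Procedure{Collapse}{$S$}
\For{each arc $a$ of $N$ between $S$ and a node $x\in A\setminus S$}
\State \textbf{if} $a$ enters $S$ \textbf{then} $b(x)\gets b(x)+c_a$
\State $b(x)\gets b(x)-(u_a+\varepsilon)$\label{ln:rebate}
\EndFor
\State $Z\gets Z\cup S$; remove $S$ and all its arcs from $N$
\EndProcedure
\end{algorithmic}
\caption{Eliminating the temporary arc.}\label{fig:drain}
\end{figure}

We call the decreases of $b$ in Lines~\ref{ln:remove} and~\ref{ln:rebate} \emph{rebates}. A \emph{step} is an insertion (up to the call of \textsc{Drain}), a toggle, a shrink, a removal or a collapse.

\subsection{Correctness}
We show that two invariants hold after every step:
\begin{itemize}
\item[(I1)] $s(X)\ge\varepsilon$ for all nonempty $X\subseteq A$;
\item[(I2)] $-1/P\le y_x\le24P^4$ for all $x\in A$.
\end{itemize}
The analysis uses the potential function $F=L+B$, where
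\[
L(y)=\sum_{a\in N}c_a\Delta_a^+-\sum_{x\in A}b(x)y_x,\qquad
B(y)=\sum_{a\in N}\Bigl(\ln c_a-\tfrac12\ln(1+c_a|\Delta_a|)\Bigr).
\]
The terms of an arc $a$ in $F$ together have derivative $\varphi_a$ with respect to $\Delta_a$. Hence $\partial F/\partial y_x=\gamma(x)$.

\begin{lemma}\label{lem:center}
When \textsc{Center} stops, the heights are centered. Each toggle lowers $F$ by at least $1/(512\alpha^2)$.
\end{lemma}
\begin{proof}
Between toggles, $\Delta_a$ is within $\tau/\tilde u_a$ of its value at the last refresh. A toggle moves only arcs of its cut, each by $\tau/\omega\le\tau/\tilde u_a$. So the deviation is at most $2\tau/\tilde u_a$ at all times, even along a toggle. Since $1/u_a$ is $1$-Lipschitz in $\Delta_a$, this gives $|\tilde u_a/u_a-1|\le2\tau\le1/16$. In this range $d\varphi_a/d\Delta_a=u_a^2/2\le\tilde u_a^2$, so $|\varphi_a-\tilde\varphi_a|\le2\tau\tilde u_a$. Therefore $|\gamma(X)-\tilde\gamma(X)|\le2\tau\tilde u(X)$ for every cut $X$.

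If $\beta/\omega\le1/(8\alpha)$, then $|\tilde\gamma(X)|\le\tilde u(X)/8$. Hence $|\gamma(X)|\le\frac3{16}\cdot\frac{17}{16}u(X)\le u(X)/4$.

Otherwise the derivative of $F$ along the toggle is $\gamma(C)\le-\beta+2\tau\omega\le-\omega/(16\alpha)$. This includes the case $\rho\in C$, in which the toggle lowers the heights in $A\setminus C$. Multiplying by $\eta=\tau/\omega$ gives the claim.
\end{proof}

\begin{lemma}\label{lem:totals}
The sum of all rebates is less than $1$. So is the sum of the slacks $s(S)$ of all collapsed sets, each taken just before its collapse.
\end{lemma}
\begin{proof}
A collapse removes $\deg(S)$ arcs, so $\sum_S\deg(S)\le2\mu$. Lemma~\ref{lem:sep} gives $\sum_Su(S)\le4q\mu/H$. The rebates therefore total at most $4q\mu/H+2\mu\varepsilon+2\mu/H<1$.

Every boundary arc of $S$ has its higher end in $S$. Its term in~\eqref{eq:slack} is thus $u_a/2$. The heights are centered, so $s(S)\le\frac34u(S)$, and the second claim follows.
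\end{proof}

\begin{lemma}\label{lem:slack}
If (I1) and (I2) hold before a step, then (I1) holds after it.
\end{lemma}
\begin{proof}
A toggle changes no slack, and a removal lowers none.

\emph{Insertion of $v$.} Sets without $v$ keep their slack. The slack of a set $X\ni v$ is at least $s(X\setminus\{v\})+P-d(v)$ minus the capacity of all arcs of $D$ leaving $v$. This is at least $1$.

\emph{Shrink of $a$.} Put $r=c_a-\varphi_a$. The definition of $\varphi_a$ gives
\begin{equation}\label{eq:res}
r\ge\frac1{2(\Delta_a^++1/c_a)} .
\end{equation}
Here $\Delta_a\le H+1$ and $1/c_a<H$, so $r\ge1/(6H)$. Only sets $X$ entered by $a$ are affected. By centering, $|\gamma(X)|$ is at most half the total of the two sums in~\eqref{eq:slack}, so $s(X)\ge r/2$. After the shrink, $s(X)\ge r/4\ge\varepsilon$.

\emph{Collapse of $S$.} Let $X\subseteq A\setminus S$ be nonempty, and let $J$ be the set of arcs between $X$ and $S$ in either direction. If $J=\emptyset$, then $s(X)$ does not change. Otherwise, each $a\in J$ has its higher end in $S$, so its term in~\eqref{eq:slack} for $X$ is $c_a-u_a/2$. Every other boundary arc of $X$ has a term of at least $u_a/2$. By centering, $s(X)\ge\sum_{a\in J}(c_a-u_a)$. The collapse changes $s(X)$ by $\sum_{a\in J}(u_a+\varepsilon-c_a)$, which leaves at least $\varepsilon$.
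\end{proof}

\begin{lemma}\label{lem:pot}
Invariants (I1) and (I2) hold after every step. There are $O(\alpha^2\mu\log P)$ toggles and shrinks in total.
\end{lemma}
\begin{proof}
We first note that (I1) implies, for every height vector $z$,
\begin{equation}\label{eq:L}
L(z)\ge\varepsilon\|z^+\|_\infty+P^3\|z^-\|_\infty .
\end{equation}
Indeed, $L(z^+)=\int_0^\infty s(\{x:z_x>\theta\})\,d\theta\ge\varepsilon\|z^+\|_\infty$. Passing from $z^+$ to $z$ adds at least $P^4\|z^-\|_\infty$ on the return arcs. The other arcs have total capacity at most $2P$, and $\sum_x|b(x)|\le P$ by Lemma~\ref{lem:totals}. So the other terms change by at most $3P\|z^-\|_\infty$.

We now use induction over the steps. Suppose both invariants held before every step so far. Capacities stay in $[3/(4H),P^4]$, so under (I2) each term of $B$ has absolute value $O(\log P)$. Initially $F=0$, and the steps change it as follows.
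\begin{itemize}
\item \emph{Toggle.} $F$ falls by at least $1/(512\alpha^2)$.
\item \emph{Shrink.} The derivative of $F$ with respect to the capacity of $a$ is at least $\Delta_a^++1/(2c_a)$ throughout the shrink, where $c_a$ is the old capacity. By~\eqref{eq:res}, $F$ falls by at least $1/16$.
\item \emph{Insertion.} Moving a tail from $\rho$ to $v$ changes no rise. The new arcs add at most $P\cdot(1/P)=1$ to $L$, and each adds $O(\log P)$ to $B$.
\item \emph{Removal.} $L$ grows by at most $c_aH\le1$, and $B$ grows by $O(\log P)$.
\item \emph{Collapse of $S$.} Let $y^S$ agree with $y$ on $S$ and vanish elsewhere. An arc leaving $S$ contributes $0$ to both $L(y)$ and $L(y^S)$. An arc $a$ entering $S$ from $x$ contributes $-c_ay_x$ to their difference, which matches the increase of $b(x)$. So, apart from rebates, the new value of $L$ is $L(y)-L(y^S)$. This is at most $L(y)$ by~\eqref{eq:L}. Rebates go to nodes of height at most $H$. By Lemma~\ref{lem:sep} they add at most
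\[
H\bigl(u(S)+\varepsilon\deg(S)\bigr)\le(2q+1)\deg(S).
\]
Finally, $B$ grows by $O(\deg(S)\log P)$.
\end{itemize}
All increases of $F$ together are therefore $O(\mu\log P)$.

After the latest step, (I1) holds by Lemma~\ref{lem:slack}, and~\eqref{eq:L} gives $\|y\|_\infty\le L/\varepsilon$. Consequently
\[
L=F-B\le O(\mu)\bigl(\log P+\log(1+L)\bigr).
\]
Since $\mu<P$ and $P$ is large, this forces $L\le P^2$. Now~\eqref{eq:L} yields (I2), which completes the induction.

At all times $F\ge B\ge-O(\mu\log P)$. Together with the bound on the increases, this bounds the number of toggles and shrinks.
\end{proof}

\begin{proposition}[Correctness]\label{prop:encl}
Every operation terminates, and $Z$ is an enclosure.
\end{proposition}
\begin{proof}
Termination follows from Lemma~\ref{lem:pot}. Put $e(x)=b(x)-d_Z(x)$ for $x\in A$. For $X\subseteq A$ we have
\begin{equation}\label{eq:marg}
g(Z\cup X)-g(Z)=s(X)+e(X)-\xi(X),
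\end{equation}
where $\xi(X)$ is the capacity of the temporary arc if there is one and it enters $X$, and is $0$ otherwise. The value $e(x)$ starts at zero and changes in three ways:
\begin{itemize}
\item it falls by a rebate;
\item it grows by $c_a$ when an arc $a$ from $x$ to $Z$ is deleted from $D$;
\item it grows by $\xi(S)$ when $S$ is collapsed and $x$ is the tail of the temporary arc.
\end{itemize}
By Lemma~\ref{lem:totals}, $e(X)>-1$ for all $X\subseteq A$. After an operation, submodularity, \eqref{eq:marg} and (I1) give, for $X\subseteq U$,
\[
g(X)-g(X\cap Z)\ge g(X\cup Z)-g(Z)=s(X\setminus Z)+e(X\setminus Z)>-1 .
\]
The left side is an integer, so it is nonnegative.

For the second condition in~\eqref{eq:encl}, consider $\Psi=g(Z)+\sum_{x\in A}e(x)^+$, which starts at zero. Insertions and rebates do not raise $\Psi$. Deleting an arc from $D$ does not raise it either: if the arc enters $Z$, then $g(Z)$ falls by its capacity, and otherwise nothing changes. A collapse of $S$ adds $s(S)+e(S)-\xi(S)$ to $g(Z)$. It removes terms of total at least $e(S)$ from the sum, and adds at most $\xi(S)$ to the remaining terms. So it raises $\Psi$ by at most $s(S)$. Lemma~\ref{lem:totals} gives $g(Z)\le\Psi<1$, and $g(Z)$ is an integer.
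\end{proof}

\subsection{Running Time Analysis}
\begin{proposition}[Running time]\label{prop:encltime}
The enclosure is maintained in total time $\Oh(\mu)$. It needs to be told only about deleted arcs whose head is in the scope.
\end{proposition}
\begin{proof}
An inserted node reads its current in-arcs and files them by tail in a local search tree. The same tree supplies its arcs into $U$. Each arc of $N$ is created once, changes its tail at most once, and is removed at most once. All separators together take $O(\mu)$ height queries and heap operations. By Lemma~\ref{lem:pot} there are $\Oh(\mu)$ toggles and shrinks, and hence $\Oh(\mu)$ refreshes. Each of these events costs amortized time $\Oh(1)$ by Theorem~\ref{thm:ratio}.
\end{proof}

\begin{remark}\label{rem:round}
Logarithms occur only in the analysis, and the numbers above can be kept as multiples of $P^{-c}$ for a large constant $c$. Round toggles and shrinks down and rebates up. This preserves (I1) and changes the other bounds by constant factors. Lemma~\ref{lem:center} has room for rounding the stored widths and flows, and the separator test may use $3q$ in place of $2q$.
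\end{remark}

\subsection{Watching Many Terminals}
Let $D$ have positive integer capacities and integer node weights $\sigma(x)\ge1+\indeg(x)$. Put $f(X)=c_D^-(X)+\sigma(X)$. Let $K$ be a positive integer that is never a value of $f$. A node is \emph{exposed} if it lies in a set $X$ with $f(X)<K$. By submodularity, among the sets containing a node $t$ there is a unique inclusion-minimal minimizer of $f$. We denote it by $X_t$.

\begin{theorem}\label{thm:monitor}
Given a set $T$ of terminals, a deterministic algorithm maintains the set of exposed terminals under arc deletions in total time $\Oh(|D|+K|T|)$, where $|D|$ counts nodes and arcs. For an exposed terminal $t$ it returns the current set $X_t$ in time $\Oh(K)$.
\end{theorem}
\begin{proof}
Take a balanced binary tree whose leaves are the terminals, and let $T_j$ be the set of leaves below the tree node $j$. At $j$ we maintain an enclosure $Z_j$ for
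\[
g_j(X)=f(X)-K|X\cap T_j| .
\]
The scope at the root of the tree is all of $D$. The scope of any other tree node is the enclosure of its parent. A deletion is first passed to all tree nodes whose scope contains its head; each node of $D$ keeps a list of them. Then new members of enclosures are inserted into the scopes of the children, from the top down.

From $g_j(Z_j)\le0$ we get
\begin{equation}\label{eq:size}
\sigma(Z_j)\le f(Z_j)\le K|T_j| .
\end{equation}
So the children of $j$ can use $\mu=K|T_j|$. These values sum to at most $2K|T|$ at each depth, and Proposition~\ref{prop:encltime} gives the total time.

Let $Z_t$ be the enclosure at the leaf $t$. If $t\in Z_t$, then $f(Z_t)<K$ by~\eqref{eq:size} and the choice of $K$, so $t$ is exposed. Conversely, let $t\in X\cap T_j$ and $f(X)<K$, with $X$ in the scope of $j$. By~\eqref{eq:encl},
\[
f(X\cap Z_j)+K|(X\setminus Z_j)\cap T_j|\le f(X)<K .
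\]
As $f\ge0$, it follows that $t\in Z_j$ and $f(X\cap Z_j)\le f(X)$. Applying this along the path from the root to $t$ shows that $t\in Z_t$ and $f(X\cap Z_t)\le f(X)$ for every $X\ni t$ with $f(X)<K$.

Thus $t$ is exposed iff $t\in Z_t$, and in that case $X_t\subseteq Z_t$. To find $X_t$, contract the nodes outside $Z_t$ into a source and drop the arcs into it. Add an arc of capacity $\sigma(x)$ from the source to each $x\in Z_t$, and compute a maximum flow to $t$. Then $X_t$ is the set of nodes that reach $t$ in the residual network. By~\eqref{eq:size} this network has size $O(K)$.
\end{proof}

\section{Maximal $k$-Connected Subgraphs}
The algorithm works with \emph{instances}. An instance starts with a subgraph of $G$ that has $n'$ vertices and $m'$ edges. Its current graph $\Gamma$ loses edges by deletions and vertices by peeling. To \emph{peel} a side $S$ means to start a new instance on $\Gamma[\overline S]$ and then to remove $S$ from $\Gamma$. The remainder stays in the old instance and keeps its data structures. The first instance starts with $G$.

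Small instances are treated directly. In the edge version, a single vertex is simply reported. In the vertex version, an instance with $n'\le k$ is discarded. One with $k<n'<8k$ is solved from scratch initially and after each deletion, by splitting along proper sides as in Lemma~\ref{lem:split}. From now on we assume $n'\ge2$ in the edge version and $n'\ge8k$ in the vertex version.

\subsection{Weak Sets}
When an instance starts, we fix the weights $w(v)=1+\lfloor m'/n'\rfloor+\deg(v)$, where $\deg(v)$ counts in- and out-edges. Let $M$ be their sum. Then $M\le n'+3m'$ and $w(v)\ge M/(3n')$. Put
\[
\ell=\max\{0,\lfloor\log_2(M/(6k))\rfloor\}.
\]
Consider the edges of $\Gamma$ with head in a set $S$. Let $\vol^-(S)$ be $w(S)$ plus the number of these edges in the edge version, and $w(S)$ plus the number of their distinct tails in the vertex version. Define $\vol^+$ in the same way on the reversed graph. For a side, $\vol$ has the sign of the side. Note that $w(S)\le\vol(S)\le2w(S)$.

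A nonempty set $S$ is \emph{$0$-weak} if $S=V(\Gamma)$ and $|S|\le3n'/4$. For $1\le i\le\ell+1$, it is \emph{$i$-weak} if it is $0$-weak or if it is a side with
\begin{align}
2^i|\partial S|+\vol(S)&<2^ik &&(\text{for } i\le\ell),\label{eq:weak}\\
|S|&\le n'/2 &&(\text{for } i=\ell+1).\notag
\end{align}

\begin{lemma}\label{lem:weak}
\begin{enumerate}
\item[(a)] Let $\Gamma'$ be a subgraph of $\Gamma$ that meets $S$. If $S$ is a side of $\Gamma$, then $S\cap V(\Gamma')$ is a side of $\Gamma'$. The same holds for $i$-weak sets.
\item[(b)] Every $(i-1)$-weak set is $i$-weak.
\item[(c)] If $\Gamma$ has no $(i-1)$-weak set, then every side $S$ has $w(S)\ge2^{i-2}$.
\item[(d)] If $\Gamma$ is nonempty and has no $(\ell+1)$-weak set, then it is $k$-connected.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The boundary, the volume and the cardinality can only shrink.

(b) Inequality~\eqref{eq:weak} says $\vol(S)<2^i(k-|\partial S|)$, which persists as $i$ grows. It also implies $w(S)<2^\ell k\le M/6$, and hence $|S|\le n'/2$.

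(c) For $i=1$ use $w(S)\ge1$. For $i\ge2$ we have $2w(S)\ge\vol(S)\ge2^{i-1}(k-|\partial S|)\ge2^{i-1}$.

(d) $\Gamma$ has more than $3n'/4$ vertices, which is more than $k$ in the vertex version. If it had a proper side, then this side or its opposite would have at most $n'/2$ vertices.
\end{proof}

By (a), an induced subgraph that has no $i$-weak set is disjoint from all $i$-weak sets of $\Gamma$. So removing $i$-weak sets until none is left always ends in the same graph, the largest induced subgraph without $i$-weak sets. We call it $\core_i(\Gamma)$. It may be empty. An instance aims to keep $\Gamma=\core_{\ell+1}(\Gamma)$.

\subsection{Algorithm Description}
\para{Probes.}
For each level $1\le i\le\ell+1$, the instance draws $p_i=\lceil C2^{-i}M\ln m\rceil$ independent \emph{probes} when it starts, where $C$ is a large constant. In the current graph a probe may have an \emph{answer}.
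\begin{itemize}
\item For $i\le\ell$, a probe is a vertex $t$, drawn with probability $w(t)/M$. It has an answer if $t$ lies in a side that satisfies~\eqref{eq:weak}. We take the first sign for which this holds. The answer is the inclusion-minimal minimizer of the left side of~\eqref{eq:weak} among the sets containing $t$.
\item For $i=\ell+1$, a probe is a pair $(t,r)$. Here $t$ is drawn as before, and $r$ is drawn independently and uniformly from the $n'$ vertices. It has an answer if both vertices are in $\Gamma$ and some side $S$ has $t\in S$ and $r\notin\overline S$. A fixed deterministic minimum cut computation on $\Gamma$ selects such a side. The answer is this side or its opposite, whichever has fewer vertices, with ties going to the former.
\end{itemize}
An answer of level $i$ is an $i$-weak side that contains a vertex of its probe. It depends only on the probe and the current graph, and not on the history of any data structure.

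\para{Cleaning.}
An instance calls \textsc{Clean}$(\ell+1)$ (Figure~\ref{fig:clean}) when it starts. When an edge of $G$ is deleted, we delete it from all current graphs that contain it, and each affected instance calls \textsc{Clean}$(\ell+1)$. We report the nonempty current graphs and the solutions of the small instances.

\begin{figure}[ht]
\begin{algorithmic}[1]
\Procedure{Clean}{$i$}
\If{$i=0$}
\State \textbf{if} $V(\Gamma)$ is $0$-weak \textbf{then} peel $V(\Gamma)$
\State \Return
\EndIf
\Loop
\State \Call{Clean}{$i-1$}
\State \textbf{if} no probe of level $i$ has an answer \textbf{then} \Return
\State compute the answers $S_1,\dots,S_h$ of all probes of level $i$\Comment{all in the same graph}
\For{$j=1,\dots,h$}
\State \textbf{if} $S_j\cap V(\Gamma)\ne\emptyset$ \textbf{then} peel $S_j\cap V(\Gamma)$
\EndFor
\EndLoop
\EndProcedure
\end{algorithmic}
\caption{Removing all $i$-weak sets. Each peeled set is a side by Lemma~\ref{lem:weak}(a).}\label{fig:clean}
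\end{figure}

\subsection{Correctness}
The answers in one round need not cover all weak sets. The next lemma shows that the lower levels remove what they miss.

\begin{lemma}\label{lem:round}
Fix a graph $\Gamma$ without $(i-1)$-weak sets, independently of the probes of level $i$. Let $W$ be the union of its $i$-weak sets, and let $Y$ be the union of the answers of level $i$ in $\Gamma$. With probability at least $1-Mm^{-C/32}$,
\[
\core_{i-1}(\Gamma-Y)=\core_{i-1}(\Gamma-W).
\]
\end{lemma}
\begin{proof}
Reveal the probes one by one. Let $Y_j$ be the union of the answers, in $\Gamma$, of the first $j$ probes. Put $\Gamma_j=\core_{i-1}(\Gamma-Y_j)$ and $w_j=w(W\cap V(\Gamma_j))$. The graphs $\Gamma_j$ decrease with $j$. Condition on the first $j$ probes, and suppose $w_j>0$.

We claim that, with probability at least $w_j/(8M)$, the next probe has an answer in $\Gamma$ that meets $\Gamma_j$. Its vertex $t$ lies in $W\cap V(\Gamma_j)$ with probability $w_j/M$. Then $t$ lies in an $i$-weak side $S^*$ of $\Gamma$, which is not $0$-weak by the assumption on $\Gamma$. If $i\le\ell$, the probe has an answer containing $t$. If $i=\ell+1$, the piece of $S^*$ has at most $5n'/8$ vertices. The nonempty graph $\Gamma_j$ has more than $3n'/4$ vertices. So with probability at least $1/8$ the vertex $r$ lies in $\Gamma_j$ and outside this piece. Then the probe has an answer containing $t$ or $r$. This proves the claim.

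For such an answer $S$, the set $S\cap V(\Gamma_j)$ is a side of $\Gamma_j$. It has weight at least $2^{i-2}$ by Lemma~\ref{lem:weak}(c). It is contained in $W$ and disjoint from $\Gamma_{j+1}$. Hence
\[
\mathbb E[w_{j+1}]\le\bigl(1-2^{i-5}/M\bigr)\mathbb E[w_j],\qquad\text{and so}\qquad
\mathbb E[w_{p_i}]\le Mm^{-C/32}.
\]
Since $w_{p_i}$ is a nonnegative integer, it is zero with the stated probability. In that case $\core_{i-1}(\Gamma-Y)\subseteq\Gamma-W\subseteq\Gamma-Y$, and the two cores coincide.
\end{proof}

\begin{lemma}\label{lem:clean}
Fix an instance and its sequence of deletions. With high probability, every call of \textsc{Clean}$(\ell+1)$ replaces $\Gamma$ by $\core_{\ell+1}(\Gamma)$.
\end{lemma}
\begin{proof}
Let $\mathcal P_i$ be the process in which every call of \textsc{Clean}$(i)$ is replaced by the assignment $\Gamma\gets\core_i(\Gamma)$. In $\mathcal P_0$ the graph evolves as in the algorithm, and in $\mathcal P_{\ell+1}$ it evolves as claimed. We compare $\mathcal P_{i-1}$ with $\mathcal P_i$.

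Fix the probes of all levels above $i$. Since answers depend only on the current graph, this fixes the input $\Gamma$ of every level-$i$ call in $\mathcal P_i$. For each such input define
\[
\Gamma^0=\core_{i-1}(\Gamma),\qquad \Gamma^{h+1}=\core_{i-1}(\Gamma^h-W^h),
\]
where $W^h$ is the union of the $i$-weak sets of $\Gamma^h$. This sequence decreases strictly until it reaches $\core_i(\Gamma)$. Over all calls these graphs form one decreasing chain, so at most $n'+m'+1$ of them are distinct. None depends on the probes of level $i$. Thus, with high probability, the conclusion of Lemma~\ref{lem:round} holds for all of them.

In that event, some probe has an answer in $\Gamma^h$ iff $W^h\ne\emptyset$. Peeling the answers and taking $\core_{i-1}$ then gives $\Gamma^{h+1}$. By induction over the calls, every level-$i$ call in $\mathcal P_{i-1}$ has the same input and result as in $\mathcal P_i$. A union bound over the $O(\log m)$ levels completes the proof.
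\end{proof}

\begin{lemma}\label{lem:count}
There are $O(n\log n)$ instances that are not discarded. The sum of $n'+m'$ over them is $O(m\log n)$ in the edge version and $O(m\log n+k^2n\log^2n)$ in the vertex version.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:weak}, every peeled set is $(\ell+1)$-weak. Its piece therefore has at most $3n'/4$ vertices, and the recursion has depth $O(\log n)$. In the edge version, the instances of one depth are vertex-disjoint.

In the vertex version, let $S_1,\dots,S_h$ be the sides peeled from one instance whose pieces have more than $k$ vertices, in order. We have $|\overline{S_j}|-k\le|S_j|$, and $\overline{S_h}$ avoids the earlier sides. Hence $\sum_j(|\overline{S_j}|-k)\le n'-k$. So each depth has at most $n$ instances, with at most $(k+1)n$ vertices in total. An edge of a piece stays in the parent graph only if both its ends lie in $\partial S$. So the total number of edges grows by at most $k^2n$ per depth.
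\end{proof}

\begin{proposition}[Correctness]\label{prop:corr}
With high probability, the reported sets are the maximal $k$-connected sets of $G$, initially and after every deletion.
\end{proposition}
\begin{proof}
First let the deletions be fixed in advance. By Lemma~\ref{lem:split}, the maximal $k$-connected sets of $G$ are at all times those of the current graphs of the instances, without repetition. The initial graph and the deletions of an instance do not depend on its own probes. By Lemmas~\ref{lem:clean} and~\ref{lem:count} and a union bound, every instance that is not small keeps its graph free of $(\ell+1)$-weak sets. By Lemma~\ref{lem:weak}(d), that graph is empty or $k$-connected.

The deletions may also depend on the families of sets reported earlier. Fix the adversary's random bits and consider the deletions it makes when it always sees the correct family. This sequence is fixed in advance, and the real execution follows it until the first error.
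\end{proof}

\subsection{Running Time Analysis}
\begin{lemma}\label{lem:probes}
An instance can keep track of which probes have answers, and compute all answers requested by \textsc{Clean}, in total time $\Oh(kM)$.
\end{lemma}
\begin{proof}
We remove a vertex by deleting its edges, and we ignore probes with a removed vertex. An answer contains a vertex of its probe, so each probe is answered at most once.

\emph{Levels $i\le\ell$.} We describe the sign $-$; the other sign uses the reversed graph. The network $D$ has a node for each vertex, and additional nodes called \emph{gates}. In the edge version every edge has its own gate. In the vertex version all edges with the same tail share one gate. A gate has one in-arc, of capacity $2^{i+1}$, from that tail. Each edge gives an arc of capacity $2^{i+1}k$ from its gate to its head, and this arc is deleted together with the edge. Put $\sigma(v)=2w(v)$ for vertices, $\sigma=2$ for gates, and $K=2^{i+1}k-1$. All values of $f$ are even, so Theorem~\ref{thm:monitor} applies with the probes as terminals.

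For $S\subseteq V(\Gamma)$, let $\hat S$ consist of $S$ and all gates with an arc into $S$. Then
\[
f(\hat S)=2\bigl(2^i|\partial^-S|+\vol^-(S)\bigr),
\]
so $f(\hat S)<K$ iff~\eqref{eq:weak} holds. Conversely, let $f(X)<K$ and $S=X\cap V(\Gamma)$. No arc from a gate enters $X$, so $\hat S\subseteq X$. No arc leads from $X\setminus\hat S$ to $\hat S$, so $f(\hat S)\le f(X)$. Hence a probe $t\in V(\Gamma)$ has an answer of this sign iff it is exposed, and the answer is $X_t\cap V(\Gamma)$. The cost of the level, including all answers, is $\Oh(M+Kp_i)=\Oh(kM)$.

\emph{Level $\ell+1$.} Since $2^{\ell+1}>M/(6k)$, there are $O(k\log m)$ probes. A probe with $t=r$ never has an answer. By Menger's theorem, any other probe has an answer iff the maximum flow from $r$ to $t$ or from $t$ to $r$ is less than $k$. In the edge version, edges have capacity $1$. In the vertex version, edges have capacity $k$ and vertices other than $r$ and $t$ have capacity $1$. By Theorem~\ref{thm:flow}, watching both flows and computing one minimum cut takes time $\Oh(M)$ per probe.
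\end{proof}

\begin{proposition}[Running time]\label{prop:time}
For every outcome of the random choices, the total time is $\Oh(km)$ in the edge version and $\Oh(km+k^{O(1)}n)$ in the vertex version.
\end{proposition}
\begin{proof}
Every iteration of the loop in \textsc{Clean} returns or removes a vertex. So each level of an instance is called $O((n'+m')\log m)$ times. Peeling $S$ scans $S$ and its edges, which are then removed. In the vertex version it also makes $O(k^2)$ adjacency tests. Each edge of $G$ keeps a list of the instances that contain it. With Lemma~\ref{lem:probes}, an instance costs $\Oh(k(n'+m'))$, plus $\Oh(k^2n')$ in the vertex version.

A small instance of the vertex version sees $O(k^2)$ deletions. Each recomputation has recursion depth $O(k)$, with $O(k)$ subproblems per depth by the count in Lemma~\ref{lem:count}. It therefore takes time $k^{O(1)}$. Summing over all instances with Lemma~\ref{lem:count} gives the claim.
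\end{proof}

Propositions~\ref{prop:corr} and~\ref{prop:time} give our main result.

\begin{theorem}\label{thm:main}
The maximal $k$-edge-connected subgraphs of a digraph with $m\ge n$ edges can be computed, and maintained under any sequence of edge deletions, in total time $k\cdot m^{1+o(1)}$. The same holds for the maximal $k$-vertex-connected subgraphs with total time $k^{O(1)}m^{1+o(1)}$. With high probability all outputs are correct.
\end{theorem}

\section{Conclusion}
For every constant $k$, the maximal $k$-edge- and $k$-vertex-connected subgraphs of a digraph can be found in almost-linear time, even under deletions. Three questions remain. The factor $m^{o(1)}$ comes from Theorems~\ref{thm:flow} and~\ref{thm:ratio}, and it is open whether it can be made polylogarithmic or constant. Randomness enters only through the probes, so a deterministic way of choosing them would derandomize the algorithm. Finally, a single directed minimum cut can be found without the factor $k$~\cite{FLSW}, and we do not know whether the same is true of the whole decomposition.

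\end{document}
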